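\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{propos}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corol}[lemma]{Corollary}
\newtheorem{defin}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\eps}{\epsilon}
\newcommand{\tens}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\rk}{\mathrm{rank}}
\newcommand{\df}{\mathrm{def}}

\title[Partial conjugation and nuclear $C^*$-algebras]{Partial conjugation and the first order theory of nuclear $C^*$-algebras}
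\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use complex conjugation of vector bundles to introduce `partial conjugation' of an inductive system of $C^*$-algebras, in which conjugation is applied on some components of the spectrum and not on the others. In this way we obtain continuum many simple separable unital AH algebras with unique trace which have the same Elliott invariant, the same Cuntz semigroup and the same first order theory, but no two of which are stably isomorphic. This gives a negative answer to the question of Farah, Hart, Lupini, Robert, Tikuisis, Vignati and Winter whether the Elliott invariant and the theory together classify simple separable unital nuclear $C^*$-algebras. The classification still fails if one adds any further Borel invariant with values in a standard Borel space. The algebras are separated by an orientation carried by the three-torus.
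\end{abstract}

\maketitle

\section{Introduction}

Simple separable unital nuclear $C^*$-algebras which have finite nuclear dimension and satisfy the universal coefficient theorem are classified by their Elliott invariant, that is, by ordered $K$-theory and traces \cite{EGLN,TWW}. Examples of R\o rdam \cite{Ror} and Toms \cite{Toms1,Toms2} show that this fails for nuclear algebras in general, and one would like to know what has to be added to the invariant. One candidate is the Cuntz semigroup $\Cu$, which separates the examples of Toms. Another is the first order theory of the algebra in continuous logic, which records every property that can be expressed by norms of polynomials and quantifiers over the unit ball. Two algebras with the same theory are called elementarily equivalent.

Question~1 of the memoir \cite{FHL} of Farah, Hart, Lupini, Robert, Tikuisis, Vignati and Winter asks whether elementarily equivalent simple separable unital nuclear $C^*$-algebras with the same Elliott invariant must be isomorphic. Its authors give counterexamples when nuclearity is dropped, having the theory of the Calkin algebra, and they leave open even the exact case. We know of no later exact or nuclear counterexample.

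We show that the answer is no, even if the Cuntz semigroup is added. Our main result, Theorem~\ref{main}, provides continuum many simple separable unital AH algebras with unique trace, pairwise not stably isomorphic, which share their theory, their Elliott invariant, their Cuntz semigroup and also the finer invariant $\Cu(C(\T)\tens\,\cdot\,)$ of \cite{ADPS}. The family can be chosen so that any one prescribed Borel invariant with values in a standard Borel space is constant on it as well.

We use the language of Beggs and Majid \cite{BM}, in which complex conjugation is treated as a functor on a monoidal category, with `real' objects being those equipped with an isomorphism to their conjugate. It is well known that the Elliott invariant and the Cuntz semigroup do not distinguish an algebra from its conjugate, or equivalently its opposite; see \cite{DHP}. Now bundles on a disconnected space form a product of bar categories, so there the functor can be applied to some factors only. If the components of an inductive system communicate only through point evaluations, this partial conjugation still preserves both invariants, because a positive matrix is unitarily equivalent to its conjugate. With infinitely many components we get one algebra for each sequence of signs. We shall put a three-torus in each component and show that an isomorphism remembers the signs, up to one overall sign. The reason is that no linear map of $H^1(\T^3;\Q)$ induces a negative scalar on $H^2(\T^3;\Q)$. Finally, the system depends on a sequence of digits, any finite number of which can be changed without affecting the limit, and a zero-one law then makes the theory constant almost everywhere.

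Several ingredients come from earlier work. Twisting point evaluations by bundles with non-vanishing Euler class is Villadsen's second construction \cite{Vil}, which has recently been used in \cite{ELN,Toms3} for other purposes. Coupling towers through point evaluations is due to Hirshberg and Phillips \cite{HP1}. They also found uncountably many simple AH algebras with the same Elliott invariant and radius of comparison \cite{HP2}, separated by comparison properties of their corners, and so by information which the Cuntz semigroup contains. Storing a $p$-adic number in a torsion-free group is a classical device \cite{Fuchs}. That the theory is a Borel invariant is in \cite{FTT}, and this was played off against the complexity of isomorphism in \cite{CCF} to obtain elementarily equivalent AF algebras which are not isomorphic. Those have different Elliott invariants. What we add is partial conjugation and the rigidity result of Section~\ref{secrigid}.

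The paper is arranged in this way. Section~\ref{secbar} sets up bundles as a bar category, with the two basic examples that we need. Section~\ref{secalg} constructs the algebras and describes their $K$-theory. Section~\ref{secsame} shows that partial conjugation preserves the Elliott invariant and the Cuntz semigroup, and Section~\ref{secrigid} that it changes the stable isomorphism class. Section~\ref{sectheory} treats elementary equivalence and completes the proof. The measurability needed there is checked in the appendix.

Two limits of the result should be noted. The elementarily equivalent algebras are found by a measure argument, so we do not name a particular pair. Also our spaces have very fast dimension growth, and we make no claim about algebras of stable rank one or real rank zero.

Throughout, $\N=\{0,1,2,\dots\}$, $\T$ is the circle, $\Z_3\subset\Q_3$ are the $3$-adic integers and numbers, and $\CK$ is the algebra of compact operators on $\ell^2$. Cohomology and Chern classes are rational unless other coefficients are shown, though we remember that $c_1$ is integral. We often omit pull-backs along the projections of a product.

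\section{Bundles as a bar category}\label{secbar}

\subsection{The bar functor on bundles}

We recall from \cite{BM} that a bar category is a monoidal category with a covariant functor $V\mapsto\overline V$ and coherent isomorphisms
\[ \mathrm{bb}:V\to\overline{\overline V},\qquad \Upsilon:\overline{V\tens W}\to\overline W\tens\overline V,\qquad 1\to\overline 1,\]
the first two natural in $V,W$. A star object is an object $V$ with a morphism $\star:V\to\overline V$ such that $\overline\star\circ\star=\mathrm{bb}$.

Hermitian vector bundles on a compact space form a bar category, by taking conjugate vector spaces fibrewise. The star structures that we use are antiunitary involutions. Direct sums and pull-backs of star objects are star objects, as are trivial bundles. We write $\End(V)$ for the $C^*$-algebra of endomorphisms of $V$. On morphisms the bar functor is an antilinear $*$-isomorphism $\End(V)\to\End(\overline V)$, so a star structure on $V$ gives an antilinear $*$-automorphism of $\End(V)$.

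We shall use two standard facts \cite{Hus}. Isomorphic Hermitian bundles are unitarily isomorphic. A bundle of rank $r>d/2$ on a finite complex of dimension $d$ has a trivial summand of rank $r-\lfloor d/2\rfloor$.

\subsection{Basic Example: Projective spaces}\label{exproj}

Let $L$ be the hyperplane bundle on $\CP^k$ and $\ell=c_1(L)$. Then
\[ Q=L\oplus\overline L \]
is a star object, by exchange of the summands, and its total Chern class is $1-\ell^2$. We take $[1:0:\dots:0]$ as base point. The map
\[ \sigma[z_0:\dots:z_k]=[z_0^3:\dots:z_k^3] \]
is surjective, fixes the base point and has $\sigma^*L\cong L^{\tens3}$. We have $K^0(\CP^k)=\Z[h]/(h^{k+1})$ with $h=[L]-1$. Hence
\begin{equation}\label{frob}
(\sigma^s)^*h=(1+h)^{3^s}-1\ \in\ 3h\,K^0(\CP^k)\qquad\text{when }3^s>k .
\end{equation}

\subsection{Basic Example: The three-torus}\label{extorus}

Let $T=\T^3$, with base point the identity, and let $u_1,u_2,u_3$ be the standard basis of $H^1(T;\Z)$. The products $u_\mu u_\nu$ with $\mu<\nu$ are a basis of $H^2(T;\Z)$. On the reduced group $\tilde K^0(T)$ the Chern character is just $c_1$, and it is an isomorphism onto $H^2(T;\Z)$. The squaring map of $T$ acts on this group as multiplication by $4$.

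For $a\in H^2(T;\Z)$ let $\Lambda_a$ be a line bundle with first Chern class $a$. Then
\begin{equation}\label{torusbar}
\overline{\Lambda_a}\cong\Lambda_{-a},\qquad \Lambda_a\oplus\Lambda_{-a}\cong T\times\C^2 .
\end{equation}
For the second, a rank two bundle on $T$ has a trivial line as a summand, and here the complement has $c_1=0$.

Thus bar acts as $-1$ on $\tilde K^0(T)$. The next lemma says that this sign cannot come from degree one. A linear map $g$ of $H^1(T)$ induces the map $\wedge^2g:u_\mu u_\nu\mapsto g(u_\mu)g(u_\nu)$ of $H^2(T)$.

\begin{lemma}\label{sign}
If $g$ is a $\Q$-linear map of $H^1(T)$ and $\wedge^2g=s\cdot\id$, then $s\ge0$.
\end{lemma}
\begin{proof} In dimension three $\det(\wedge^2g)=(\det g)^2$, so $s^3$ is a square in $\Q$. \end{proof}

\subsection{Partial conjugation}

\begin{defin}\label{partial}
Let $X$ be a finite disjoint union of spaces $X_i$ and let $\eps_i\in\{\pm1\}$. The partial conjugate $V^\eps$ of a bundle $V$ on $X$ is $V$ over those $X_i$ with $\eps_i=1$, and $\overline V$ over the others. The partial conjugate $f^\eps$ of a morphism $f$ is defined in the same way.
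\end{defin}

This is a real-linear functor which respects sums and adjoints. If $V$ is a star object then it gives a real-linear $*$-automorphism of $\End(V)$, linear on some summands and antilinear on the rest.

\section{A family of simple AH algebras}\label{secalg}

\subsection{The spaces}

Let $I_n=\{0,1,\dots,n+2\}$. We define recursively integers $k_n,N_n$ and spaces
\[ Z_n=T\times\CP^{k_1}\times\dots\times\CP^{k_n},\qquad X_n=I_n\times Z_n,\qquad d_n=\dim Z_n,\]
starting from $Z_0=T$ and $N_0=1$. We fix a metric on each $Z_n$. The maps between them are the surjections
\[ \rho_n:Z_{n+1}\to Z_n,\qquad \rho_n(t,z_1,\dots,z_{n+1})=(t^2,\sigma z_1,\dots,\sigma z_n).\]
Given $Z_n$, choose a finite set $S_n'\subset Z_n$ whose image in $Z_l$ is $2^{-n}$-dense for every $l\le n$, and put
\begin{equation}\label{growth}
S_n=I_n\times S'_n,\qquad N_{n+1}=(7+2|S_n|)\,N_n,\qquad k_{n+1}=2\,d_nN_{n+1}.
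\end{equation}

We write $X_{n,i}=\{i\}\times Z_n$, with base point $o_{n,i}$. We regard $T$ as a subspace of $X_{n,i}$ by using base points in the other factors. We write $\ell_t,h_t,Q_t$ for the data of Section~\ref{exproj} on the factor $\CP^{k_t}$. Define $\pi_n:X_{n+1}\to X_n$ to be $\rho_n:X_{n+1,i}\to X_{n,i}$ for $i\in I_n$, and to be constant with value $o_{n,2}$ on the new component $i=n+3$. Accordingly we put $i^-=i$ in the first case and $i^-=2$ in the second.

\subsection{The connecting functors}

Let $\CD\subset H^2(T;\Z)$ be the set of the $27$ classes whose coordinates lie in $\{-1,0,1\}$. Our parameter space is the Cantor set
\[ \Omega=\prod_{n\ge0}\CD^{I_{n+1}},\]
with elements $b=(b_{n,i})$. A sequence of signs $\eps\in\{\pm1\}^\N$ acts on it by $(\eps b)_{n,i}=\eps_i\,b_{n,i}$.

\begin{defin}\label{Phidef}
For $b\in\Omega$ the functor $\Phi^b_n$ from bundles on $X_n$ to bundles on $X_{n+1}$ is given over $X_{n+1,i}$ by
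\[ \Phi^b_n(V)=\pi_n^*V\ \oplus\ Q_{n+1}\tens\Big(V_{o_{n,i^-}}\oplus\bigoplus_{x\in S_n}V_x\ \oplus\ \Lambda_{b_{n,i}}\tens V_{o_{n,0}}\ \oplus\ \Lambda_{-b_{n,i}}\tens V_{o_{n,1}}\Big),\]
and by the same formula on morphisms. Here $V_x$ is the fibre at $x$.
\end{defin}

If $V$ has rank $r_i$ on $X_{n,i}$, then $\Phi_n^b(V)$ has on $X_{n+1,i}$ the rank
\begin{equation}\label{ranks}
3\,r_{i^-}+2\Big(|S_n'|\sum_{l\in I_n}r_l+r_0+r_1\Big),
\end{equation}
where the bracket does not depend on $i$.

Let $E_0$ be the trivial line bundle on $X_0$ and let $E_{n+1}=\Phi_n^0(E_n)$, using the parameter with all digits zero. Then $E_n$ has constant rank $N_n$. On each component it is a sum of trivial bundles and pull-backs of the $Q_t$, so it is a star object. The fibres of $E_n$ at $o_{n,0}$ and $o_{n,1}$ have the same dimension, so by (\ref{torusbar})
\[ \Phi^b_n(E_n)\cong E_{n+1}\qquad\text{for every }b.\]
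This is the reason for using two marked components with opposite twists. We fix one such unitary isomorphism for each of the finitely many values of $(b_{n,i})_{i\in I_{n+1}}$. Then $\Phi_n^b$ gives a unital injective $*$-homomorphism $\phi_n^b:A_n\to A_{n+1}$, where $A_n=\End(E_n)$. We define the AH algebra
\[ A_b=\varinjlim\,(A_n,\phi^b_n).\]
It is separable, unital and nuclear. Note that the $A_n$ do not depend on $b$.

\begin{propos}\label{basic}
Each $A_b$ is simple and has a unique tracial state $\tau$. If $b$ and $b'$ differ in only finitely many coordinates then $A_b\cong A_{b'}$.
\end{propos}
\begin{proof} Let $0\ne f\in A_n$, so that $f$ is non-zero on some open subset of $X_n$. For large $m$ some $x\in S_m$ is mapped into this set, and then the image of $f$ in $A_m$ is non-zero at $x$. Its image in $A_{m+1}$ is therefore non-zero at every point, and so is full. Hence $A_b$ is simple.

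For self-adjoint $f\in A_n$ let $\hat f:X_n\to\R$ be its normalised fibrewise trace. At $y\in X_{n+1,i}$ the function belonging to $\phi^b_n(f)$ has the value
\[ \frac{\hat f(\pi_ny)+2\hat f(o_{n,i^-})}{7+2|S_n|}+\text{a constant independent of $y$ and $i$}.\]
So the oscillation of $\hat f$ is at least halved at each step. Every tracial state of $A_m$ is integration of $\hat f$ against a probability measure, so all tracial states of $A_b$ agree on $f$. One exists by compactness.

For the last statement, $\phi_n^b=\phi_n^{b'}$ for all large $n$. \end{proof}

\subsection{$K$-theory and $3$-adic classes}

We have $K_0(A_b)=\varinjlim K^0(X_n)$ with the maps $[V]\mapsto[\Phi_n^bV]$. A class is positive precisely when it is represented by a bundle at some stage, and $[1]$ is represented by $E_n$. In the same way $K_0(C(Y)\tens A_b)=\varinjlim K^0(Y\times X_n)$ for a finite complex $Y$, where $V_x$ in Definition~\ref{Phidef} now means the restriction of $V$ to $Y\times\{x\}$. In particular:
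\begin{equation}\label{pullback}
\text{a class which is zero on every $Y\times\{x\}$ is mapped by $(\id\times\pi_n)^*$.}
\end{equation}

For $y\in K_0(A_b)$ we write $y_n\in K^0(X_n)$, for large $n$, for a compatible sequence of representatives, and $r_{n,i}(y)$ for the rank of $y_n$ on $X_{n,i}$. The proof of Proposition~\ref{basic} shows that
\begin{equation}\label{tracelimit}
r_{n,i}(y)/N_n\to\tau(y)\qquad(n\to\infty).
\end{equation}
By (\ref{ranks}), for fixed $i,l$ the number $3^{-n}(r_{n,i}(y)-r_{n,l}(y))$ is independent of $n$, as long as $y_n$ is defined and $i,l\in I_n$. It gives a homomorphism $K_0(A_b)\to\Z[1/3]$. In particular we put
\[ \Delta(y)=\tfrac12\,3^{-n}\big(r_{n,0}(y)-r_{n,1}(y)\big).\]

We need some particular classes. Let $q_{n,i}\in K_0(A_b)$ be the class of the trivial line bundle on $X_{n,i}$, extended by zero, and let
\[ \delta=q_{0,0}-q_{0,1},\qquad\text{so that }\Delta(\delta)=1.\]
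Let $\CR\subset K_0(A_b)$ be the subgroup of classes all of whose ranks vanish at some stage, and hence at all later stages. Let $G_i\subset\CR$ be the subgroup of classes represented, at some stage $n$, by the pull-back to $X_{n,i}$ of an element of $\tilde K^0(T)$, extended by zero. We call a class {\em $p$-divisible} if it is divisible in $K_0(A_b)$ by every power of $p$.

\begin{lemma}\label{div}
{\rm(a)} The elements of $G_i$ are $2$-divisible and have trace zero.

{\rm(b)} Every $2$-divisible class of trace zero lies in $\CR$.

{\rm(c)} $\CR$ is generated by the $G_i$ together with $3$-divisible classes.

{\rm(d)} $\delta\in3^nK_0(A_b)+\CR$ for every $n$.
\end{lemma}
\begin{proof} (a) By (\ref{pullback}) the connecting maps multiply $\tilde K^0(T)$ by $4$. The trace is zero by (\ref{tracelimit}).

(b) A homomorphism to $\Z[1/3]$ kills $2$-divisible classes. So at each stage all the ranks of the class are equal, to $r$ say at stage $n$, and its trace is then $r/N_n$. Hence $r=0$.

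(c) By the K\"unneth formula, a class of rank zero on $X_{n,i}$ is the sum of one pulled back from $\tilde K^0(T)$ and one in the ideal $J_n\subset K^0(X_{n,i})$ generated by $h_1,\dots,h_n$. By (\ref{pullback}) and (\ref{frob}), $J_n$ is mapped into $3J_m$ for large $m$. Repeating this shows that its elements are $3$-divisible in the limit.

(d) By (\ref{ranks}) and induction the ranks of $\delta$ at stage $n$ are $(3^n,-3^n,0,\dots,0)$. So $\delta-3^n(q_{n,0}-q_{n,1})\in\CR$. \end{proof}

The digits are recorded by the $3$-adic classes
\[ \beta_i(b)=\sum_{n\,:\,i\in I_{n+1}}(3/4)^n\,b_{n,i}\ \in\ H^2(T;\Z_3),\qquad \beta_i(\eps b)=\eps_i\,\beta_i(b).\]

\begin{propos}\label{chi}
For each $i\in\N$ the $3$-adic limit
\[ \chi_i(y)=\lim_{n\to\infty}4^{-n}\,c_1\big(y_n|_{T\subset X_{n,i}}\big)\]
exists and defines a homomorphism $\chi_i:K_0(A_b)\to H^2(T;\Z_3)$. In $H^2(T;\Q_3)$ we have
\[ \chi_i(y)\ \in\ \Delta(y)\,\beta_i(b)+H^2(T;\Q).\]
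For $y\in\CR$ the sequence is constant from any stage at which the ranks vanish. The map $\chi_i$ is non-zero on $G_i$ and zero on $G_l$ for $l\neq i$.
\end{propos}
\begin{proof} On $T\subset X_{n+1,i}$ the bundle $Q_{n+1}$ is trivial of rank two. So for $i\in I_n$ Definition~\ref{Phidef} gives
\[ c_1(y_{n+1}|_T)=4\,c_1(y_n|_T)+2\big(r_{n,0}(y)-r_{n,1}(y)\big)b_{n,i}.\]
After division by $4^{n+1}$ the last term is $\Delta(y)(3/4)^nb_{n,i}$. Every term of the sequence lies in $H^2(T;\Z[1/2])\subset H^2(T;\Z_3)$, and the statements follow. \end{proof}

\section{Invariants which do not see the signs}\label{secsame}

We recall that for positive $f,f'$ in a stable $C^*$-algebra, $f\precsim f'$ means that $v_nf'v_n^*\to f$ for some sequence $v_n$. The Cuntz semigroup $\Cu(B)$ is the ordered semigroup of the resulting equivalence classes in $B\tens\CK$. We use two published results. The functor $\Cu$ preserves sequential inductive limits \cite{CEI}. If $W$ is a point or a circle, then two positive elements of $C(W)\tens\CK$ with the same rank at every point are Cuntz equivalent \cite{Rob}.

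\begin{theorem}\label{same}
For all $b\in\Omega$ and $\eps\in\{\pm1\}^\N$ the algebras $A_b$ and $A_{\eps b}$ have isomorphic Elliott invariants. For $W$ a point or a circle there is an isomorphism
\[ \Cu(C(W)\tens A_b)\cong\Cu(C(W)\tens A_{\eps b})\]
preserving the class of the unit.
\end{theorem}
\begin{proof} We view an element $f$ of $B_n=C(W)\tens A_n\tens\CK$ as a field of compact operators on $E_n\tens\ell^2$ over $W\times X_n$. Using the star structure of $E_n$ and the usual conjugation of $\ell^2$, partial conjugation $f\mapsto f^\eps$ gives a real-linear $*$-automorphism $\kappa_n$ of $B_n$. The definitions of Cuntz comparison and of addition do not involve complex scalars. So $\kappa_n$ induces an automorphism of $\Cu(B_n)$, and this fixes the class of the unit.

We claim that $\kappa_{n+1}\phi_n^b(f)$ and $\phi_n^{\eps b}\kappa_n(f)$ are Cuntz equivalent for every positive $f\in B_n$. They are unitarily equivalent to
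\[ (\Phi^b_nf)^\eps\qquad\text{and}\qquad\Phi_n^{\eps b}(f^\eps)\]
respectively, and we compare these summand by summand over $W\times X_{n+1,i}$. If $i\in I_n$, then the first summand of each is $\pi_n^*(f^\eps)$. Every other summand of $\Phi_n^bf$ has the form $1_F\tens f_x$, where $f_x$ is the restriction of $f$ to $W\times\{x\}$ and $F$ is one of
\[ \C,\qquad Q_{n+1},\qquad Q_{n+1}\tens\Lambda_{b_{n,i}},\qquad Q_{n+1}\tens\Lambda_{-b_{n,i}}.\]
(The first occurs only on the new component.) Since $\C$ and $Q_{n+1}$ are star objects, (\ref{torusbar}) and $\Upsilon$ show that conjugating $F$ has the same effect, up to unitary isomorphism, as changing the sign of $b_{n,i}$. So the corresponding summands of our two operators involve isomorphic bundles $F$, and differ at most in that $f_x$ is replaced by $\overline{f_x}$. These have the same rank at every point of $W$, so they are Cuntz equivalent, and they remain so after tensoring with $1_F$. This proves the claim.

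The maps $\Cu(\kappa_n)$ therefore form an isomorphism between the two inductive systems of Cuntz semigroups, and hence give an isomorphism of the limits.

Take $W$ to be a point and $f$ a projection. Then $f_x$ and $\overline{f_x}$ are projections of the same rank, and the same comparison gives a Murray--von Neumann equivalence. So the $\kappa_n$ induce an order isomorphism $K_0(A_b)\to K_0(A_{\eps b})$ preserving $[1]$. It preserves all the ranks, and hence by (\ref{tracelimit}) the pairing with the unique trace. Finally, the point evaluations factor through matrix algebras and contribute nothing to $K_1$. Thus $K_1(A_b)=\varinjlim(K^1(X_n),\pi_n^*)$ is independent of $b$. \end{proof}

\begin{remark}\rm
The argument breaks down when $W$ carries a line bundle which is not isomorphic to its conjugate. This suggests looking for the signs in bundles with a torus of parameters, as we do next.
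\end{remark}

\section{Recovering the signs}\label{secrigid}

\subsection{The defect of a bundle}

\begin{defin}
Let $M$ be a connected finite complex. The defect of $\zeta\in K^0(M)$ is
\[ \df(\zeta)=\rk(\zeta)-\max\{l\ge0: c_l(\zeta)\ne0\}.\]
\end{defin}

The defect of a bundle is non-negative. Since the total Chern class is multiplicative, we have
\begin{equation}\label{superadd}
\df(\zeta+\zeta')\ \ge\ \df(\zeta)+\df(\zeta').
\end{equation}
The following lemma says that a bundle of defect one, whatever its rank, constrains its perturbations somewhat as a line bundle would. We write $\gamma^{(s,s')}$ for the K\"unneth component of $\gamma\in H^*(Y\times Z)$ in $H^s(Y)\tens H^{s'}(Z)$.

\begin{lemma}\label{defect}
Let $Y,Z,M$ be connected finite complexes, with $H^*(M)$ concentrated in even degrees. Let $\eta$ be a bundle on $Z\times M$, and let $\eta|_M$ be its restriction to $\{z\}\times M$ for some $z\in Z$. Let $x\in K^0(Y\times Z)$ have rank zero and $c_1(x)\in H^1(Y)\tens H^1(Z)$. Suppose that $\eta+x$ is the class of a bundle on $Y\times Z\times M$.

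{\rm(a)} If $\df(\eta|_M)=0$ then $c_1(x)=0$.

{\rm(b)} If $\df(\eta|_M)\le1$ then $\ch(x)^{(2,2)}=\frac12c_1(x)^2$.
\end{lemma}
\begin{proof} Let $r$ be the rank of $\eta$ and $l=r-\df(\eta|_M)$, so that $c_l(\eta|_M)\ne0$. We grade $H^*(Y\times Z\times M)$ by the three K\"unneth degrees. The components of $c(\eta)$ have degrees $(0,s,2t)$ with $s$ even, and those of $c(x)$ have degrees $(s,s',0)$. Also $c(x)^{(2,0)}=0$ by hypothesis. It follows that the components of $c(\eta)c(x)$ of degrees $(1,1,2l)$ and $(2,2,2l)$ are
\[ c_1(x)\tens c_l(\eta|_M)\qquad\text{and}\qquad c_2(x)^{(2,2)}\tens c_l(\eta|_M).\]
They are components of $c_{l+1}(\eta+x)$ and $c_{l+2}(\eta+x)$ respectively, and $\eta+x$ is a bundle of rank $r$. If $l=r$ the first vanishes, giving (a). If $l\ge r-1$ the second vanishes, so $c_2(x)^{(2,2)}=0$. Then (b) follows from $\ch_2=\frac12c_1^2-c_2$. \end{proof}

\subsection{Stable isomorphisms}

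Let $\theta:A_b\tens\CK\to A_{b'}\tens\CK$ be an isomorphism. We use primes for $\tau,\Delta,\chi_i$ on the target. By uniqueness of the traces, $\tau'\circ\theta_*=\lambda\tau$ on $K_0(A_b)$ for some $\lambda>0$. For $\theta^{-1}$ the constant is $1/\lambda$.

\begin{propos}\label{product}
Suppose that $\lambda\le1$. For every $i'\in\N$ there are $i\in\N$ and a $\Q$-linear map $g$ of $H^1(T)$, with $\wedge^2g\ne0$, such that
\[ \chi'_{i'}\circ\theta_*=\wedge^2g\circ\chi_i\qquad\text{on }\CR .\]
\end{propos}
\begin{proof} Fix $i'$, and fix for the moment a non-empty finite set $I\subset\N$ and a stage $n$ with $I\subset I_n$.

\smallskip\noindent{\em Step 1: a test class in the source.} Let $Y$ be a second copy of $T$, with classes $y_\mu$ corresponding to the $u_\mu$, and let $\iota:Y\to Y$ be inversion. It acts on $H^s(Y)$ by $(-1)^s$. Let $P$ be the line bundle on $Y\times T$ with $c_1(P)=\sum_\mu y_\mu u_\mu$. For $\mu<\nu$ let $f_{\mu\nu}\in\tilde K^0(Y)$ and $e_{\mu\nu}\in\tilde K^0(T)$ have Chern characters $y_\mu y_\nu$ and $u_\mu u_\nu$. Since $c_1(P)^4=0$,
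\[ \ch([P]+\iota^*[P]-2)=c_1(P)^2=-2\sum_{\mu<\nu}y_\mu y_\nu\,u_\mu u_\nu .\]
The Chern character is injective on $K^0(Y\times T)$, so $w=[P]-1$ satisfies
\[ w+\iota^*w=-2\sum_{\mu<\nu}f_{\mu\nu}\times e_{\mu\nu}.\]

For $i\in I$ we pull $w$ back to $Y\times X_{n,i}$ and $e_{\mu\nu}$ back to $X_{n,i}$, and extend by zero. This gives $w^i\in K_0(C(Y)\tens A_b)$ and $e^i_{\mu\nu}\in G_i$. Now $P$ is trivial on each $Y\times\{t\}$, so (\ref{pullback}) applies to $w^i$. Hence for every $j\ge n$ the class $q_{j,i}+w^i$ is that of a line bundle on $Y\times X_{j,i}$, and in particular it is positive.

\smallskip\noindent{\em Step 2: its image.} Put $x^i=(\id\tens\theta)_*w^i$ and $z^i_{\mu\nu}=\theta_*e^i_{\mu\nu}$. The map $(\id\tens\theta)_*$ commutes with $\iota^*$ and with exterior multiplication by $K^0(Y)$, as one sees on projections. So
\[ x^i+\iota^*x^i=-2\sum_{\mu<\nu}f_{\mu\nu}\times z^i_{\mu\nu}.\]
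By Lemma~\ref{div}(a),(b) the $z^i_{\mu\nu}$ have all ranks zero at a late enough stage. Choose a stage $j_0$ of the target system, with $i'\in I_{j_0}$, at which all these classes are represented, the ranks vanish and the displayed equation holds. At this stage and all later ones,
\begin{equation}\label{evenpart}
\text{the part of $\ch(x^i)$ of even degree in $Y$ is }-\sum_{\mu<\nu}y_\mu y_\nu\,\ch(z^i_{\mu\nu}).
\end{equation}
The restriction of $x^i$ to $Y$ times any point thus has Chern character zero, and so is zero. By (\ref{pullback}), at later stages $x^i$ is just pulled back from stage $j_0$. It also follows from (\ref{evenpart}) that $x^i$ has rank zero and that $c_1(x^i)$ has only a component of degree $(1,1)$.

\smallskip\noindent{\em Step 3: the defect is at most one.} Let $\xi=\theta_*[1]$, a positive class of trace $\lambda\le 1$. By (\ref{tracelimit}) we can choose $j\ge\max(n,j_0,1)$ such that $\xi$ is represented by a bundle at stage $j$ and
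\begin{equation}\label{small}
r_{t,i'}(\xi)<2(N_t-1)\qquad\text{for all }t\ge j .
\end{equation}
Put $\eta^i=\theta_*q_{j,i}$. The bundle $E_j^{\oplus d_j}$ has a trivial summand of rank $d_j(N_j-1)$. Applying $\theta$, we see that
\[ \zeta=d_j\,\xi-d_j(N_j-1)\sum_{i\in I}\eta^i\]
is positive. So are $\eta^i$ and, by Step~1, $\eta^i+x^i$. Choose $m>j$ such that all these classes are represented by bundles at stage $m$, with the stated relations between them holding in $K$-theory at that stage. From now on we work on the component
\[ X_{m,i'}=Z_j\times M,\qquad M=\CP^{k_{j+1}}\times\dots\times\CP^{k_m},\]
and we restrict to $M$ over the base point of $Z_j$.

By Definition~\ref{Phidef} and induction, $\xi|_M$ is the sum of a trivial bundle of rank $r_{j,i'}(\xi)$ and, for each $t$ with $j<t\le m$, of $a_t$ copies of $(\sigma^{m-t})^*Q_t$. Here $2a_t=r_{t,i'}(\xi)-r_{t-1,i'}(\xi)\ge0$. Hence
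\[ c(d_j\,\xi|_M)=\prod_{t=j+1}^m\big(1-9^{m-t}\ell_t^2\big)^{d_ja_t}.\]
By (\ref{small}) and (\ref{growth}) we have $2d_ja_t\le2d_{t-1}N_t=k_t$, so the top term of this product is non-zero. Therefore
\[ \df(d_j\,\xi|_M)=d_j\,r_{j,i'}(\xi)<2\,d_j(N_j-1).\]
On the other hand, (\ref{superadd}) and $\df(\zeta|_M)\ge0$ show that the left hand side is at least $d_j(N_j-1)\sum_{i\in I}\df(\eta^i|_M)$. Defects are integers, so
\begin{equation}\label{atmostone}
\sum_{i\in I}\df(\eta^i|_M)\le1 .
\end{equation}

\smallskip\noindent{\em Step 4: products.} By Step~2 the class $x^i$ on $Y\times Z_j\times M$ is pulled back from $Y\times Z_j$, and likewise the $z^i_{\mu\nu}$ are pulled back from $Z_j$. Moreover
\[ c_1(x^i)=\sum_\mu y_\mu v^i_\mu,\qquad\text{with }v^i_\mu\in H^1(Z_j)=H^1(T).\]
By (\ref{atmostone}) we may apply Lemma~\ref{defect}(b) to $\eta^i$ and $x^i$. Together with (\ref{evenpart}) it gives
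\[ -\sum_{\mu<\nu}y_\mu y_\nu\,c_1(z^i_{\mu\nu})=\tfrac12c_1(x^i)^2=-\sum_{\mu<\nu}y_\mu y_\nu\,v^i_\mu v^i_\nu .\]
So $c_1(z^i_{\mu\nu})=v^i_\mu v^i_\nu$, and by Proposition~\ref{chi}
\[ \chi'_{i'}(\theta_*e^i_{\mu\nu})=4^{-m}v^i_\mu v^i_\nu,\qquad \chi_i(e^i_{\mu\nu})=4^{-n}u_\mu u_\nu .\]
Define $g_i(u_\mu)=2^{n-m}v^i_\mu$. Every element of $G_i$ has a non-zero multiple in the span of the $e^i_{\mu\nu}$, and $H^2(T;\Q_3)$ is torsion-free. Hence
\[ \chi'_{i'}\circ\theta_*=\wedge^2g_i\circ\chi_i\qquad\text{on }G_i .\]
By (\ref{atmostone}) and Lemma~\ref{defect}(a), $g_i=0$ for all but at most one $i\in I$.

\smallskip\noindent{\em Step 5: conclusion.} The finite set $I$ was arbitrary, so $\chi'_{i'}\circ\theta_*$ is non-zero on at most one of the groups $G_i$. It kills $3$-divisible classes, as it takes values in $H^2(T;\Z_3)$, and so does each $\chi_i$. By Lemma~\ref{div}(c) and the last statement of Proposition~\ref{chi}, there are therefore $i$ and $g$ with $\chi'_{i'}\circ\theta_*=\wedge^2g\circ\chi_i$ on all of $\CR$.

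Finally, take an element of the group $G_{i'}$ of the target on which $\chi'_{i'}$ is non-zero. Its preimage under $\theta_*$ is $2$-divisible and has trace zero, so it lies in $\CR$ by Lemma~\ref{div}(b). Hence $\wedge^2g\neq0$. \end{proof}

\begin{defin}
We call $b\in\Omega$ generic if the number $1$ and the coordinates of all the $\beta_i(b)$, $i\in\N$, with respect to the basis $u_\mu u_\nu$ are linearly independent over $\Q$ in $\Q_3$.
\end{defin}

\begin{theorem}\label{rigid}
If $b$ is generic and $A_{\eps b}\tens\CK\cong A_{\eps'b}\tens\CK$, then $\eps'=\eps$ or $\eps'=-\eps$.
\end{theorem}
\begin{proof} The conclusion is symmetric in $\eps$ and $\eps'$, so we may suppose that the isomorphism $\theta$ has $\lambda\le1$. Put $\omega=\Delta'(\theta_*\delta)\in\Q$. Fix $i'$ and take $i$ and $g$ from Proposition~\ref{product}. The homomorphism
\[ \psi=\chi'_{i'}\circ\theta_*-\wedge^2g\circ\chi_i\]
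on $K_0(A_{\eps b})$ vanishes on $\CR$, and takes its values in a finitely generated $\Z_3$-submodule $U$ of $H^2(T;\Q_3)$. By Lemma~\ref{div}(d), $\psi(\delta)\in3^nU$ for all $n$, so $\psi(\delta)=0$. By Proposition~\ref{chi} this implies
\[ \omega\,\eps'_{i'}\,\beta_{i'}(b)-\eps_i\,(\wedge^2g)\,\beta_i(b)\ \in\ H^2(T;\Q).\]
The matrix of $\wedge^2g$ is rational and non-zero. As $b$ is generic, we must have $i=i'$ and
\[ \wedge^2g=\omega\,\eps_{i'}\eps'_{i'}\cdot\id .\]
Lemma~\ref{sign} now gives $\omega\,\eps_{i'}\eps'_{i'}>0$. But $\omega$ does not depend on $i'$, so neither does $\eps_{i'}\eps'_{i'}$. \end{proof}

\section{Elementary equivalence}\label{sectheory}

We recall \cite{FHL} that formulas in the language of unital $C^*$-algebras are built from norms of $*$-polynomials, by applying continuous real functions and by taking suprema and infima over the unit ball. A sentence $\varphi$ is a formula without free variables, and it has a real value $\varphi^A$ in each algebra $A$. The theory of $A$ is the list of these values. It is determined by the values of a fixed countable set of sentences.

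We can treat other invariants at the same time. A separable $C^*$-algebra with a chosen generating sequence is coded by a point of $\R^\N$, namely the list of the norms of all $*$-polynomials in the generators with coefficients in $\Q(\sqrt{-1})$; see \cite{FTT}. By a {\em Borel invariant} we mean a Borel map from the set of such codes to a standard Borel space, whose value depends only on the isomorphism class of the algebra.

We give $\Omega$ and $\{\pm1\}^\N$ the products of the uniform probability measures on their finite factors.

\begin{propos}\label{zeroone}
Let $F$ be a Borel invariant. There is a Borel set $\Omega_0\subset\Omega$ of full measure such that every $b\in\Omega_0$ is generic, and the theory of $A_b$ and the value $F(A_b)$ are the same for all $b\in\Omega_0$.
\end{propos}
\begin{proof} By Lemma~\ref{borel} the functions $b\mapsto\varphi^{A_b}$ and $b\mapsto F(A_b)$ are Borel. By Proposition~\ref{basic} they are unchanged when finitely many coordinates of $b$ are changed. Kolmogorov's zero-one law shows that each is constant almost everywhere, and we need only countably many $\varphi$.

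Each coordinate of each $\beta_i(b)$ is a sum $\sum_n(3/4)^ns_n$ with independent uniform digits $s_n\in\{-1,0,1\}$, and different coordinates use disjoint sets of digits. If two digit sequences first differ at $n$, then the difference of their sums has $3$-adic valuation exactly $n$. So the coordinates are independent random variables without atoms. Any one non-trivial rational linear relation between them and $1$ therefore has probability zero, and there are countably many such relations. \end{proof}

\begin{theorem}\label{main}
Let $F$ be any Borel invariant. There is a family of continuum many simple separable unital AH algebras, each with a unique tracial state, such that:

{\rm(1)} their Elliott invariants are all isomorphic;

{\rm(2)} their Cuntz semigroups are all isomorphic, as are the Cuntz semigroups of their tensor products with $C(\T)$, by maps preserving the class of the unit;

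{\rm(3)} they are all elementarily equivalent, and $F$ takes the same value on all of them;

{\rm(4)} no two of them are stably isomorphic.
\end{theorem}
\begin{proof} Take $\Omega_0$ from Proposition~\ref{zeroone}. Each map $b\mapsto\eps b$ preserves the measure on $\Omega$, so the Borel set $\{(b,\eps):\eps b\in\Omega_0\}$ has full measure. By Fubini's theorem there is $b\in\Omega_0$ such that $\eps b\in\Omega_0$ for almost every $\eps$. The Borel set
\[ \Sigma=\{\eps:\ \eps_0=1,\ \eps b\in\Omega_0\}\]
then has measure $1/2$, and so has the cardinality of the continuum. We take the algebras $A_{\eps b}$ with $\eps\in\Sigma$. They are simple with unique trace by Proposition~\ref{basic}. Parts (1) and (2) are Theorem~\ref{same}, and (3) holds by the choice of $\Omega_0$. Part (4) is Theorem~\ref{rigid}, since $b$ is generic and $\Sigma$ never contains both $\eps$ and $-\eps$. \end{proof}

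\begin{corol}
Question~1 of {\rm\cite{FHL}} has a negative answer. The Elliott invariant, the Cuntz semigroup and the theory, taken together, do not determine a simple separable unital nuclear $C^*$-algebra up to isomorphism, or even up to stable isomorphism.
\end{corol}

\begin{remark}\rm
Under the continuum hypothesis, elementarily equivalent separable $C^*$-algebras have isomorphic ultrapowers with respect to any free ultrafilter on $\N$ \cite{FHS}. In that case all the algebras of Theorem~\ref{main} have the same ultrapower.
\end{remark}

\appendix

\section{Measurability}

The theory is known to be a Borel invariant in general \cite{FTT}. For our family there is a short direct proof, which we include. We write $\phi^b_{n,m}:A_n\to A_m$ and $\phi^b_{n,\infty}:A_n\to A_b$ for the maps of the inductive system.

\begin{lemma}\label{borel}
For every sentence $\varphi$ and every Borel invariant $F$, the functions $b\mapsto\varphi^{A_b}$ and $b\mapsto F(A_b)$ on $\Omega$ are Borel.
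\end{lemma}
\begin{proof} Fix a countable dense subset $C_m$ of the unit ball of each $A_m$. We show, by induction on a formula $\varphi$ with $s$ free variables, that
\[ b\mapsto\varphi^{A_b}\big(\phi^b_{n,\infty}(\mathbf a)\big)\]
is Borel for every $n$ and every $s$-tuple $\mathbf a$ in the unit ball of $A_n$. For the norm of a polynomial this function is constant, since $\phi^b_{n,\infty}$ is isometric. Applying a continuous function preserves the property.

Suppose that $\varphi(\mathbf x)=\sup_y\psi(\mathbf x,y)$. The images of the $C_m$ with $m\ge n$ are together dense in the unit ball of $A_b$, and $\psi$ is uniformly continuous. So our function is
\[ \sup_{m\ge n}\ \sup_{c\in C_m}\ \psi^{A_b}\big(\phi^b_{m,\infty}(\phi^b_{n,m}(\mathbf a)),\ \phi^b_{m,\infty}(c)\big).\]
The map $\phi^b_{n,m}$ depends on only finitely many coordinates of $b$. Hence $\Omega$ splits into finitely many clopen sets on each of which $\phi^b_{n,m}(\mathbf a)$ is constant, and on each of these the induction hypothesis applies to $\psi$. A countable supremum of Borel functions is Borel. Infima are treated in the same way, and the case $s=0$ is the first assertion.

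For the second, enumerate the disjoint union of the $C_m$ once and for all. The images of its elements form a generating sequence of $A_b$. The norm of a polynomial in finitely many of them can be computed at a finite stage, and so depends on only finitely many coordinates of $b$. The code of $A_b$ is therefore a continuous function of $b$, and $F(A_b)$ is Borel. \end{proof}

\begin{thebibliography}{99}

\bibitem{ADPS}
Antoine R., Dadarlat M., Perera F. \& Santiago L., {\sl Recovering the Elliott invariant from the Cuntz semigroup}, Trans. Amer. Math. Soc. 366 (2014) 2907--2922.

\bibitem{BM}
Beggs E.J. \& Majid S., {\sl Bar categories and star operations}, Algebr. Represent. Theory 12 (2009) 103--152.

\bibitem{CCF}
Carlson K., Cheung E., Farah I., Gerhardt-Bourke A., Hart B., Mezuman L., Sequeira N. \& Sherman A., {\sl Omitting types and AF algebras}, Arch. Math. Logic 53 (2014) 157--169.

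\bibitem{CEI}
Coward K.T., Elliott G.A. \& Ivanescu C., {\sl The Cuntz semigroup as an invariant for $C^*$-algebras}, J. Reine Angew. Math. 623 (2008) 161--193.

\bibitem{DHP}
Dadarlat M., Hirshberg I. \& Phillips N.C., {\sl Simple nuclear $C^*$-algebras not equivariantly isomorphic to their opposites}, J. Noncommut. Geom. 12 (2018) 1227--1253.

\bibitem{EGLN}
Elliott G.A., Gong G., Lin H. \& Niu Z., {\sl On the classification of simple amenable $C^*$-algebras with finite decomposition rank, II}, arXiv:1507.03437.

\bibitem{ELN}
Elliott G.A., Li C.G. \& Niu Z., {\sl A simple separable $C^*$-algebra which is not singly generated}, arXiv:2608.13707.

\bibitem{FHL}
Farah I., Hart B., Lupini M., Robert L., Tikuisis A., Vignati A. \& Winter W., {\sl Model theory of $C^*$-algebras}, Mem. Amer. Math. Soc. 271 (2021), no. 1324; arXiv:1602.08072.

\bibitem{FHS}
Farah I., Hart B. \& Sherman D., {\sl Model theory of operator algebras II: model theory}, Israel J. Math. 201 (2014) 477--505.

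\bibitem{FTT}
Farah I., Toms A.S. \& T\"ornquist A., {\sl The descriptive set theory of $C^*$-algebra invariants}, Int. Math. Res. Not. (2013) 5196--5226.

\bibitem{Fuchs}
Fuchs L., Infinite abelian groups, Vol. II, Academic Press, 1973.

\bibitem{HP1}
Hirshberg I. \& Phillips N.C., {\sl A simple nuclear $C^*$-algebra with an internal asymmetry}, arXiv:1909.10728.

\bibitem{HP2}
Hirshberg I. \& Phillips N.C., {\sl Simple AH algebras with the same Elliott invariant and radius of comparison}, preprint, 2023.

\bibitem{Hus}
Husemoller D., Fibre bundles, 3rd edition, Springer, 1994.

\bibitem{Rob}
Robert L., {\sl The Cuntz semigroup of some spaces of dimension at most two}, C. R. Math. Acad. Sci. Soc. R. Can. 35 (2013) 22--32.

\bibitem{Ror}
R\o rdam M., {\sl A simple $C^*$-algebra with a finite and an infinite projection}, Acta Math. 191 (2003) 109--142.

\bibitem{TWW}
Tikuisis A., White S. \& Winter W., {\sl Quasidiagonality of nuclear $C^*$-algebras}, Ann. of Math. 185 (2017) 229--284.

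\bibitem{Toms1}
Toms A.S., {\sl On the classification problem for nuclear $C^*$-algebras}, Ann. of Math. 167 (2008) 1029--1044.

\bibitem{Toms2}
Toms A.S., {\sl An infinite family of non-isomorphic $C^*$-algebras with identical $K$-theory}, Trans. Amer. Math. Soc. 360 (2008) 5343--5354.

\bibitem{Toms3}
Toms A.S., {\sl A simple $C^*$-algebra which is not $K_1$-injective}, arXiv:2609.09535.

\bibitem{Vil}
Villadsen J., {\sl On the stable rank of simple $C^*$-algebras}, J. Amer. Math. Soc. 12 (1999) 1091--1102.

\end{thebibliography}
\end{document}
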